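\documentclass[10pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\loc}{{\rm loc}}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\Real}{{\rm Re}\,}
\newcommand{\Int}{{\rm int}\,}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[The optimal form bound]{Unique continuation for Schr\"odinger operators: the optimal form bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in dimension three the inequality $|\Delta u|\le |Vu|$ has the strong unique continuation property as soon as $-\Delta-|V|$ is locally bounded from below. In particular, the theorems of Kinzebulatov and Shartser, which require a sufficiently small local form bound $\beta$, hold in this dimension for every $\beta<1$. This is best possible: in every dimension $d\ge3$ there is a potential with local form bound $1$ that admits a nonzero smooth solution of compact support. For $d\ge4$ we show that semiboundedness does not imply unique continuation. We also enlarge the space of solutions in all dimensions, with a sharp threshold when $d=3$.
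\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\mathbb R^d$, $d\ge3$, be open and connected, let $V\in L^1_{\loc}(\Omega)$, and let $\mathcal L^{2,1}_{\loc}$ consist of the functions $u\in L^1_{\loc}(\Omega)$ with $\Delta u\in L^1_{\loc}(\Omega)$. By a \emph{solution} we mean a complex-valued $u\in\mathcal L^{2,1}_{\loc}$ such that
\begin{equation}
\label{ineq}
|\Delta u|\le |V||u|\quad\text{a.e. in }\Omega.
\end{equation}
\emph{Weak} unique continuation (WUC) holds in a space $Y$ if no solution $u\not\equiv0$ in $Y$ vanishes on a nonempty open set. \emph{Strong} unique continuation (SUC) holds in $Y$ if no such solution has a zero of infinite order, that is, a point $x_0\in\Omega$ with $\|u\|_{L^2(B(x_0,r))}=O(r^k)$ as $r\to0$ for all $k$. We write $B(x,r)$ for open balls, $B(r):=B(0,r)$, and $\one_S$ for the indicator of $S$.

For $0<s<d/2$ put
$$
\tau_s(W):=\bigl\||W|^{\frac s2}(-\Delta)^{-s}|W|^{\frac s2}\bigr\|_{2\to2},\qquad
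\tau^{\loc}_s(V):=\sup_K\,\limsup_{\rho\to0}\,\sup_{x\in K}\tau_s(\one_{B(x,\rho)}V),
$$
where $K$ runs over the compact subsets of $\Omega$. Thus $\tau_1(W)$ is the best constant in $\int|W||f|^2\le\tau_1(W)\|\nabla f\|_2^2$, and $\tau_1^{\loc}(V)$ is the local form bound of $V$. Define
$$
F_{\beta,\loc}:=\{V\in L^1_{\loc}:\tau_1^{\loc}(V)\le\beta\},\qquad
\mathcal F^d_{\beta,\loc}:=\{V\in L^{\frac{d-1}2}_{\loc}:\tau^{\loc}_{(d-1)/2}(V)\le\beta\},
$$
$$
Y^q_V:=\{u\in\mathcal L^{2,1}_{\loc}:|V||u|^q\in L^1_{\loc}\},\qquad 1\le q\le2.
$$
The two classes of potentials coincide when $d=3$.

D.~Kinzebulatov and L.~Shartser \cite[Theorems 1 and 2]{KS} proved that there is a small $\beta_d>0$ such that, for $V\in\mathcal F^d_{\beta_d,\loc}$, WUC holds in $Y^2_V$ and SUC holds in $Y_V^2\cap W_{\loc}^{1,2d/(d+2)}$. They asked whether unique continuation holds whenever the self-adjoint Schr\"odinger operator can be defined. Even for $d=3$ their theorems leave a gap, since the operator exists for every form bound less than one, and for some potentials with form bound equal to one.

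We close this gap. Inequality (\ref{ineq}) does not see the sign of $V$, so the natural hypothesis is that all operators $-\Delta+W$ with real $W$, $|W|\le|V|$, are locally bounded from below. Accordingly, we write $V\in\mathcal S_{\loc}$ if for each compact $K\subset\Omega$ there is $\lambda\ge1$ such that
\begin{equation}
\label{form}
Q_K(f):=\|\nabla f\|_2^2+\lambda\|f\|_2^2-\int_K|V||f|^2\ \ge\ \|f\|_2^2,\qquad f\in H^1(\mathbb R^d).
\end{equation}
One has
\begin{equation}
\label{incl}
\bigcup_{\beta<1}F_{\beta,\loc}\subset\mathcal S_{\loc}\subset F_{1,\loc}.
\end{equation}
The first inclusion follows by a quadratic partition of unity. The second holds because the ratio of the kernels of $(\lambda-\Delta)^{-1}$ and $(-\Delta)^{-1}$ tends to $1$ on the diagonal. The form $Q_K$ is closable (Lemma \ref{formlem}); let $\mathcal Q_K$ be the domain of its closure. The space of solutions suited to eigenfunctions is
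$$
Y_V:=\{u\in\mathcal L^{2,1}_{\loc}:\ \chi u\in\mathcal Q_K\text{ for all compact }K\subset\Omega\text{ and all }\chi\in C_0^\infty(\Int K)\}.
$$

Every solution in $Y_V^2$ lies in $H^1_{\loc}$, and hence in $Y_V$. Indeed, on a small ball $B$ we have $\tau_1(\one_BV)<\infty$ and $\one_B\Delta u=|\one_BV|^{1/2}g$ with $g\in L^2$. So the Newtonian potential of $-\one_B\Delta u$ has finite energy, and it differs from $u$ by a function harmonic in $B$. The space $Y_V$ may contain further solutions, such as $|x|^{-1/2}$ for $d=3$ and $V=\frac14|x|^{-2}$.

Our main result is that for $d=3$ SUC holds in $Y_V$ for all $V\in\mathcal S_{\loc}$, while in the next class in (\ref{incl}) even WUC for smooth solutions fails.

As in \cite{KS}, we use the idea of E.T.~Sawyer \cite{Saw} of subtracting a Taylor polynomial from the Newtonian kernel. There are two new ingredients. First, Sawyer's pointwise estimate of the remainder holds with constant exactly $1$ (Lemma \ref{sharp}). This is enough for $\beta<1$. Second, on positive measures the estimate is strict by a definite amount (Proposition \ref{gain}). This gain takes the place of $1-\beta$ when only semiboundedness is known.

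\section{Main Results}

\begin{theorem}
\label{main}
Let $d=3$ and $V\in\mathcal S_{\loc}$. Then SUC holds in $Y_V$, and a solution in $Y_V$ that vanishes on a set of positive measure is identically zero. In particular, SUC holds in $Y_V^2$ whenever $V\in F_{\beta,\loc}$ with $\beta<1$.
\end{theorem}

A smaller form bound allows a larger space of solutions. Put $\beta(q):=4(q-1)/q^2$, so that $\beta(1)=0$ and $\beta(2)=1$.

\begin{theorem}
\label{qthm}
Let $d\ge3$, $1<q\le2$ and $V\in F_{\beta,\loc}$ with $\beta<\beta(q)$. Then every solution in $Y_V^q$ belongs to $Y_V^2\cap H^1_{\loc}$. Consequently SUC holds in $Y^q_V$ if $d=3$, and also if $d\ge4$ and $V\in\mathcal F^d_{\beta_d,\loc}$.
\end{theorem}

The next theorem shows that neither the constants $1$ and $\beta(q)$ nor the restriction $d=3$ in Theorem \ref{main} can be relaxed. In it $\Omega=\mathbb R^d$, and $C_d$ depends only on $d$.

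\begin{theorem}
\label{exthm}
In each of the following cases there are a potential $0\le V\in\bigcap_{1\le p<d/2}L^p$ and a real function $u\not\equiv0$, both vanishing outside $B(1)$, such that $-\Delta u=Vu$ and the listed properties hold.

(a) For $d\ge3$: $u\in C_0^\infty$ and $V\in F_{1,\loc}\cap\mathcal F^d_{C_d,\loc}$.

(b) For $d\ge4$: $V\in\mathcal S_{\loc}$ and $u\in Y_V$.

(c) For $d\ge3$, $1\le q<2$ and $\beta(q)<\beta<1$: $u\in Y^q_V$ and $V\in F_{\beta,\loc}\cap\mathcal F^d_{\gamma,\loc}$, where $\gamma=C_d\beta^{(d-1)/2}$.
\end{theorem}

Thus, for $d=3$, the conclusions of \cite[Theorems 1 and 2]{KS} hold if and only if $\beta<1$. Theorems \ref{main} and \ref{qthm} are proved in Section \ref{proofs}, and Theorem \ref{exthm} in Section \ref{examples}. Here is the spectral consequence.

\begin{theorem}
Let $V\in L^1(\mathbb R^3)$ be real and compactly supported, and suppose that the form of $-\Delta-|V|$ is bounded from below on $C_0^\infty$. Then the form of $-\Delta+V$ on $C_0^\infty$ is closable, and the self-adjoint operator associated with its closure has no positive eigenvalues.
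\end{theorem}

\begin{proof}
Let $K=\supp V$. The form in question is $Q_K(f)+2\int V_+|f|^2-\lambda\|f\|_2^2$. It is therefore closable, and the domain of its closure lies in $\mathcal Q_K$. Let $u$ be an eigenfunction with eigenvalue $\kappa>0$. By Lemma \ref{formlem}(i), $Vu\in L^1$ and $\Delta u=(V-\kappa)u$. By (\ref{global}) below, $u\in Y_V=Y_{|V|+\kappa}$. Outside a ball $u$ is a square integrable solution of the Helmholtz equation, so it vanishes there by Rellich's theorem (see \cite{K1}). Theorem \ref{main}, applied to $|V|+\kappa$, gives $u\equiv0$.
\end{proof}

\section{Historical context}

1) D.~Jerison and C.~Kenig \cite{JK} proved SUC for $V\in L^{d/2}_{\loc}$, and E.M.~Stein \cite{St} for potentials that are locally small in $L^{d/2,\infty}$. Potentials that are small in Morrey classes were treated by S.~Chanillo and E.T.~Sawyer \cite{CS}, A.~Ruiz and L.~Vega \cite{RV}, and T.~Wolff \cite{W1}. For $d=3$, Theorem \ref{main} turns any criterion for semiboundedness into a criterion for SUC, with no loss in the constant. For instance, by symmetric rearrangement and Hardy's inequality it is enough that
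$$
|\{|V|>t\}|\le\frac\pi6\,t^{-3/2}\quad\text{for all large }t.
$$

2) Sawyer \cite{Saw} proved unique continuation in dimension three for the Kato class, and \cite{KS} extended his method to form-bounded potentials. The closest later work known to us is that of R.~Gibara and D.~Kinzebulatov \cite{GK}, who reworked the three-dimensional proof of SUC and estimated finite orders of vanishing. Both \cite{KS} and \cite{GK} need a small local form bound, because it gets multiplied by the unspecified constant in Sawyer's estimate.

For Kato class potentials in dimension three, WUC holds in the large space $Y^1_V$ \cite[Theorem 4]{KS}. By Theorem \ref{exthm}(c), this does not extend to $\mathcal F^d_{\beta,\loc}$ for any $\beta>0$ or any $d\ge3$.

3) Wolff \cite{W2} showed that SUC can fail for large potentials in $L^{d/2,\infty}$. Counterexamples to WUC were found by C.~Kenig and N.~Nadirashvili \cite{KN} with $V\in L^1$, and by H.~Koch and D.~Tataru \cite{KT} with $V\in L^p$, $p<d/2$. What Theorem \ref{exthm} adds is exact control of the form bound. Its proof, in the spirit of these papers, smooths out the poles of a harmonic function. We do the smoothing with wells that are critical at zero energy, as in the approximation of point interactions \cite{AGHH}.

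\begin{remark}
Two questions are not settled here. For $d\ge4$ we do not determine the largest $\beta$ for which unique continuation holds in $\mathcal F^d_{\beta,\loc}$; Theorem \ref{exthm}(a) shows only that it is finite, even for WUC. Also, our hypothesis concerns $|V|$, so it does not cover the equation $\Delta u=Vu$ with an arbitrary positive part $V_+\in L^1_{\loc}$.
\end{remark}

\section{Proofs of Theorems \ref{main} and \ref{qthm}}
\label{proofs}

We denote by $G$ and $G^\lambda$ the operators $(-\Delta)^{-1}$ and $(\lambda-\Delta)^{-1}$, as well as their kernels. The total mass of a positive measure $\nu$ is $|\nu|$.

\subsection{Proof of Theorem \ref{main}}
In this subsection $d=3$, except in Lemma \ref{formlem}. Thus
$$
G(x,y)=\frac1{4\pi|x-y|},\qquad 0\le G(x,y)-G^\lambda(x,y)\le\frac{\sqrt\lambda}{4\pi}.
$$
For distinct $x,y\ne0$ let $\theta$ be the angle between $x$ and $y$. With $P_k$ the Legendre polynomials, put
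$$
[G]_N(x,y):=G(x,y)-\frac1{4\pi}\sum_{k=0}^{N-1}\frac{|x|^k}{|y|^{k+1}}P_k(\cos\theta),\qquad
k_N(x,y):=\frac{|y|^N}{|x|^N}\bigl|[G]_N(x,y)\bigr|.
$$

\begin{lemma}
\label{sharp}
For all $N\ge1$,
$$
k_N(x,y)\le\Lambda_N(\theta)\,G(x,y),\qquad\text{where}\quad
\Lambda_N(\theta)^2:=\frac1{N^2}\sum_{k=0}^{N-1}(2k+1)P_k(\cos\theta)^2\le1.
$$
\end{lemma}

\begin{proposition}
\label{gain}
There is an absolute constant $c_*>0$ such that, for all $N\ge2$, $\rho>0$ and all finite positive absolutely continuous measures $\nu$ on $B(\rho)$,
$$
\iint(G-k_N)\,d\nu\,d\nu\ \ge\ \frac{c_*}{\rho}\,|\nu|^2.
$$
\end{proposition}

In the next three lemmas $V\in\mathcal S_{\loc}$, a compact set $K\subset\Omega$ is fixed, $W:=\one_K|V|$, and $\lambda$ is as in (\ref{form}). We write $Q$ for $Q_K$ and for its closure, and give $\mathcal Q:=\mathcal Q_K$ the norm $Q^{1/2}$.

\begin{lemma}
\label{formlem}
For every $d\ge3$ the form $Q$ is closable, and the following hold.

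(i) The map $f\mapsto Wf$ is bounded from $\mathcal Q$ to $L^1$, and $Q(f,\varphi)=\int f(\lambda-\Delta-W)\varphi$ for $f\in\mathcal Q$ and real $\varphi\in C_0^\infty$.

(ii) If $f\in\mathcal Q$, then $|f|$ is the limit in $\mathcal Q$ of nonnegative functions from $C_0^\infty$.

(iii) Multiplication by a real $\chi\in C_0^\infty$ is bounded on $\mathcal Q$, and
$$
Q(\chi f)=\Real Q(f,\chi^2f)+\|f\nabla\chi\|_2^2.
$$
\end{lemma}

Suppose that $\Omega=\mathbb R^d$ and $V$ vanishes outside $K$. On functions supported in another compact set $K'$, the forms $Q_{K'}$ and $Q_K$ differ by a multiple of $\|f\|_2^2$. So in this case (iii) gives
\begin{equation}
\label{global}
\mathcal Q_K\cap\mathcal L^{2,1}_{\loc}\subset Y_V.
\end{equation}

\begin{lemma}
\label{cacc}
If $u\in Y_V$ is a solution, $\bar B(x_0,3r)\subset\Int K$ and $r\le\lambda^{-1/2}$, then
$$
\int_{B(x_0,r)}|V||u|\le Cr^{-1/2}\|u\|_{L^2(B(x_0,3r))}
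$$
with an absolute constant $C$.
\end{lemma}

\begin{lemma}
\label{pos}
Let $0\le w\in\mathcal Q$, and let $b$ be a bounded real function with $w\le G^\lambda(Ww)+b$ a.e. Then $\int Wwb\ge0$.
\end{lemma}

The four lemmas are proved at the end of the subsection.

\begin{proof}[Proof of Proposition \ref{gain}]
Denote the integral by $I$. Its integrand is nonnegative by Lemma \ref{sharp}. Some octant carries mass at least $|\nu|/8$, so we may assume that $\nu$ lives in one octant. Then $\theta\le\pi/2$. Let $a\in(0,1)$ be a small absolute constant, to be fixed in the first step.

1) \emph{Pairs with $\theta\le a/N$.} Put $t=|x|/|y|$ and suppose also that $|\log t|\le a/N$. We use the classical formula
\begin{equation}
\label{fourier}
P_k(\cos\theta)=\sum_{j=0}^k\alpha_j\alpha_{k-j}e^{i(k-2j)\theta},\qquad
\alpha_j:=4^{-j}\binom{2j}{j}\ge\frac1{2\sqrt{j+1}},
\end{equation}
whose coefficients add up to $1$. It gives $P_k(\cos\theta)=1+O(a)$ for $k<N$, so
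$$
S:=\sum_{k<N}t^kP_k(\cos\theta)=N(1+O(a)).
$$
Since $|x-y|=O(a|y|/N)$, we have $[G]_N(x,y)>0$ for small $a$. Therefore
$$
4\pi(G-k_N)(x,y)=\frac{1-t^{-N}}{|x-y|}+\frac{t^{-N}S}{|y|}.
$$
Add the same identity with $x$ and $y$ interchanged, and note that
$$
|2-t^N-t^{-N}|\le CN^2\log^2t\le CaN|x-y|/|y|.
$$
Fixing $a$ small enough, we obtain
\begin{equation}
\label{near}
4\pi\bigl[(G-k_N)(x,y)+(G-k_N)(y,x)\bigr]=\frac{2N}{|y|}(1+O(a))\ge\frac N{|y|}.
\end{equation}

Split $\mathbb R^3$ into the cones $\Gamma_i$ over the Voronoi cells of a maximal $\frac a{2N}$-separated subset of the unit sphere. Each cone has angular diameter at most $a/N$, and is within angle $a/N$ of a bounded number of the others. Let $r_j:=\rho e^{-ja/N}$ and $A_j:=\{r_{j+1}\le|x|<r_j\}$ for $j\ge0$. Then $\sum r_j\le CN\rho$. By (\ref{near}) and the Cauchy--Schwarz inequality,
$$
I\ge c\sum_{i,j}\frac N{r_j}\,\nu(\Gamma_i\cap A_j)^2
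\ge\frac{c'}\rho\sum_i\nu(\Gamma_i)^2
\ge\frac{c''}\rho\,(\nu\otimes\nu)\{\theta\le a/N\}.
$$

2) \emph{Pairs with $a/N<\theta\le\pi/2$.} Let $N/2\le k<N$ and $m:=k+1\ge2$. Every coefficient in (\ref{fourier}) is at least $1/(4m)$, so
$$
|P_k(\cos\theta)|\le\frac34+\frac14\,\frac{|\sin m\theta|}{m\sin\theta}.
$$
If $m\theta\ge2$, the last quotient is at most $\pi/4$. Otherwise $a/2\le m\theta<2$ and $m\sin\theta\ge2\sin(m\theta/2)$, so the quotient is at most $\cos(m\theta/2)\le\cos(a/4)$. As $\sum_{N/2\le k<N}(2k+1)\ge N^2/2$, it follows that $\Lambda_N(\theta)\le1-c$. By Lemma \ref{sharp}, $G-k_N\ge c/(8\pi\rho)$ for these pairs, whence
$$
I\ge\frac{c}{8\pi\rho}\,(\nu\otimes\nu)\{\theta>a/N\}.
$$
Adding the two bounds for $I$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u\in Y_V$ be a solution with a zero of infinite order at a point of $\Int K$, which we take as the origin. Fix $\rho>0$ such that
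\begin{equation}
\label{rho}
\bar B(4\rho)\subset\Int K,\qquad \frac{\sqrt\lambda}{4\pi}\le\frac{c_*}{4\rho}.
\end{equation}
We show that $u=0$ in $B(\rho)$. Since $\rho$ can be chosen locally uniformly in the centre, the set of zeros of infinite order is then open and closed in $\Omega$, which proves SUC. The constants $C$ below may depend on $u$, $V$ and $\rho$, but not on $N\ge2$ or $\varepsilon$.

Fix $\zeta\in C_0^\infty(B(2))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B(1)$, and put $\zeta_r(x):=\zeta(x/r)$. Let
$$
d\mu:=\one_{B(3\rho)}|x|^{-N}W|u|\,dx.
$$
By Lemma \ref{cacc}, $\int_{B(r)}W|u|=O(r^k)$ for all $k$. Hence, for each $N$, the measure $\mu$ is finite and $\mu(B(2\varepsilon))=o(\varepsilon)$. Also $\mu(\mathbb R^3\setminus B(\rho))\le C\rho^{-N}$.

1) \emph{A pointwise inequality.} Take $\eta\in C_0^\infty(B(4\rho))$ equal to $1$ on $B(3\rho)$. Since $\mathcal L^{2,1}_{\loc}\subset W^{1,1}_{\loc}$, the function $f:=-\Delta(\eta u)$ is in $L^1$, and $\eta u=Gf$. For fixed $x\neq0$ and $k$, the function $H(y):=|y|^{-k-1}P_k(\cos\theta)$ is harmonic for $y\ne0$. Moreover $Hf\in L^1$, and
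$$
\Bigl|\int(1-\zeta_\varepsilon)Hf\Bigr|=\Bigl|\int\eta u\,\Delta\bigl((1-\zeta_\varepsilon)H\bigr)\Bigr|
\le C_k\varepsilon^{-k-3}\int_{B(2\varepsilon)}|u|\longrightarrow0\qquad(\varepsilon\to0).
$$
So $\int Hf=0$, and $\eta u=[G]_Nf$. Using (\ref{ineq}) in $B(3\rho)$ and Lemma \ref{sharp} outside it, we get
\begin{equation}
\label{point}
|x|^{-N}|u(x)|\le\int k_N(x,y)\,d\mu(y)+C\rho^{-N}\quad\text{for a.e. }x\in B(2\rho).
\end{equation}

2) \emph{Use of semiboundedness.} For $0<\varepsilon<\rho/2$ put
$$
\chi:=\zeta_\rho-\zeta_\varepsilon,\qquad w:=\chi|x|^{-N}|u|,\qquad d\nu:=\chi\,d\mu=Ww\,dx.
$$
Then $0\le\chi\le1$, and $w\in\mathcal Q$ by Lemma \ref{formlem}(ii). Multiplying (\ref{point}) by $\chi(x)$ and using $k_N\le G$ gives
$$
w(x)\le\int k_N(x,y)\,d\nu(y)+e(x),\qquad
e(x):=\int G(x,y)|\chi(x)-\chi(y)|\,d\mu(y)+C\rho^{-N}.
$$
The kernel $G(x,y)|\zeta_r(x)-\zeta_r(y)|$ is bounded by $C/r$, because $d=3$. It vanishes unless one of the points $x,y$ lies in $B(2r)$ and one of them lies outside $B(r)$. Hence $e$ is bounded, and
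\begin{equation}
\label{err}
\int e\,d\nu\le C|\mu|\bigl(\varepsilon^{-1}\mu(B(2\varepsilon))+\rho^{-N}\bigr).
\end{equation}
Define
$$
b(x):=\int(k_N-G^\lambda)(x,y)\,d\nu(y)+e(x)\quad\text{for }x\in\supp\chi,
$$
and $b:=0$ elsewhere. For $x,y\in\supp\chi$ the difference $[G]_N-G$ is bounded and $|y|^N/|x|^N=1+O(|x-y|)$, with bounds depending on $N$ and $\varepsilon$. So $k_N-G$ is bounded there, and $b$ is a bounded function. By construction $w\le G^\lambda(Ww)+b$. Lemma \ref{pos}, Proposition \ref{gain} on $B(2\rho)$, and (\ref{rho}) now yield
$$
0\le\int b\,d\nu\le\Bigl(\frac{\sqrt\lambda}{4\pi}-\frac{c_*}{2\rho}\Bigr)|\nu|^2+\int e\,d\nu
\le-\frac{c_*}{4\rho}|\nu|^2+\int e\,d\nu .
$$

3) \emph{Conclusion.} Insert (\ref{err}) and let $\varepsilon\to0$. We obtain
$$
\mu(B(\rho))^2\le C\rho^{-N}\bigl(\mu(B(\rho))+\rho^{-N}\bigr),
$$
and therefore
$$
\int_{B(\rho)}\Bigl(\frac{\rho}{|x|}\Bigr)^N|V||u|\le C\qquad\text{for all }N\ge2.
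$$
Thus $Vu=0$ a.e. in $B(\rho)$. So $u$ is harmonic in $B(\rho)$, and having a zero of infinite order, it vanishes there.

4) \emph{Sets of positive measure.} We adapt the argument of \cite{FG}. Let the origin be a density point of $\{u=0\}$. In $B(r)$ write $u$ as the sum of $G(-\one_{B(r)}\Delta u)$ and a harmonic function. By Lemma \ref{cacc}, the norm of the first term in $L^{5/2}(B(r))$ is at most
$$
Cr^{1/5}\|\Delta u\|_{L^1(B(r))}\le Cr^{-3/10}\|u\|_{L^2(B(3r))}.
$$
By the mean value property, the harmonic term obeys the same bound in $L^{5/2}(B(r/2))$. H\"older's inequality gives
$$
\|u\|_{L^2(B(r/2))}\le C\bigl(r^{-3}|B(r)\cap\{u\ne0\}|\bigr)^{1/10}\|u\|_{L^2(B(3r))}.
$$
The coefficient tends to $0$ with $r$. By iteration the origin is a zero of infinite order, so $u\equiv0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sharp}]
The bound $\Lambda_N\le1$ follows from $|P_k|\le1$. By homogeneity and continuity we may assume that $|y|=1$ and $0<\theta<\pi$. Write $t=|x|$, $c=\cos\theta$, $P_k=P_k(c)$, and
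$$
R(t):=(1-2ct+t^2)^{1/2},\qquad S(t):=\sum_{k<N}P_kt^k,\qquad g:=1-RS.
$$
We have to show that $|g(t)|\le\Lambda_Nt^N$ for $t>0$.

We have $-Rg'=(t-c)S+R^2S'$. Let $p_k:=P_k$ for $0\le k<N$ and $p_k:=0$ otherwise. The coefficient of $t^k$ in this polynomial is $(k+1)p_{k+1}-(2k+1)cp_k+kp_{k-1}$. By the recurrence
\begin{equation}
\label{rec}
(k+1)(P_{k+1}-cP_k)=k(cP_k-P_{k-1}),
\end{equation}
only the terms $k=N-1$ and $k=N$ survive, and
$$
g'(t)=Nt^{N-1}\,\frac{P_N-tP_{N-1}}{R(t)}.
$$
Now $P_N-tP_{N-1}=(P_N-cP_{N-1})-(t-c)P_{N-1}$ and $R^2=\sin^2\theta+(t-c)^2$. By the Cauchy--Schwarz inequality, $(P_N-tP_{N-1})^2\le R^2L_N$, where
$$
L_N:=\frac{(P_N-cP_{N-1})^2}{\sin^2\theta}+P_{N-1}^2=\frac{(cP_N-P_{N-1})^2}{\sin^2\theta}+P_N^2.
$$
Use the first expression for $L_{N+1}$, the second for $L_N$, and (\ref{rec}). This gives
$$
(N+1)^2L_{N+1}=N^2L_N+(2N+1)P_N^2.
$$
Since $L_1=1$, we conclude that $L_N=\Lambda_N^2$. Hence $|g'(t)|\le\Lambda_NNt^{N-1}$, and it remains to integrate from $g(0)=0$.
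\end{proof}

\begin{proof}[Proof of Lemma \ref{formlem}]
For $f\in H^1$ we have $Q(|f|)\le Q(f)$. Take a real $\psi\in C_0^\infty$ equal to $1$ on $K$. By the Cauchy--Schwarz inequality for $Q$,
$$
\int W|f|=\int|f|(\lambda-\Delta)\psi-Q(|f|,\psi)\le CQ(f)^{1/2}.
$$
Let $f_n\in H^1$ be $Q$-Cauchy with $f_n\to0$ in $L^2$. Then $Wf_n$ converges in $L^1$, necessarily to $0$. So $Q(f_n,\varphi)\to0$ for all $\varphi\in C_0^\infty$. These $\varphi$ are $Q$-dense, whence $Q(f_n)\to0$. This proves closability, and (i) follows by continuity.

If $H^1\ni f_n\to f$ in $\mathcal Q$, then $|f_n|$ is bounded in $\mathcal Q$ and tends to $|f|$ in $L^2$. So it tends to $|f|$ weakly in $\mathcal Q$, and suitable convex combinations converge in norm. Cutting these off and mollifying proves (ii).

The identity in (iii) is a direct computation for $f\in H^1$. It also holds with $\chi$ replaced by $\tilde\chi:=(M^2-\chi^2)^{1/2}$, where $M>\max|\chi|$. Adding the two identities gives
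$$
Q(\chi f)\le Q(\chi f)+Q(\tilde\chi f)\le M^2Q(f)+C\|f\|_2^2.
$$
Now (iii) follows by continuity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cacc}]
Let $x_0=0$. Choose $0\le U\in\mathcal Q$ equal to $|u|$ on $B(3r)$. By Kato's inequality \cite{K2}, $-\Delta|u|\le|\Delta u|\le W|u|$ in $B(3r)$ in the sense of distributions. That is,
$$
Q(U,\varphi)\le\lambda\int U\varphi\qquad\text{for }0\le\varphi\in C_0^\infty(B(3r)).
$$
Take $\chi\in C_0^\infty(B(3r))$ with $0\le\chi\le1$, $\chi=1$ on $B(2r)$ and $|\nabla\chi|\le C/r$. By Lemma \ref{formlem}(ii),(iii), the last inequality extends to $\varphi=\chi^2U$, and
$$
Q(\chi U)\le\lambda\|\chi u\|_2^2+\|u\nabla\chi\|_2^2\le Cr^{-2}\|u\|^2_{L^2(B(3r))}.
$$
The cutoff $\zeta_r$ satisfies $Q(\zeta_r)\le Cr$ and $\|(\lambda-\Delta)\zeta_r\|_2\le Cr^{-1/2}$. By Lemma \ref{formlem}(i),
\[
\int\zeta_rW|u|=\int|u|(\lambda-\Delta)\zeta_r-Q(\chi U,\zeta_r)\le Cr^{-1/2}\|u\|_{L^2(B(3r))}.\qedhere
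\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{pos}]
Give the real space $H^1$ the scalar product $(f,g):=\int(\nabla f\cdot\nabla g+\lambda fg)$. The operator $Af:=G^\lambda(Wf)$ satisfies $(Af,g)=\int Wfg$. Hence $0\le A\le1$ and $Q(f,g)=((1-A)f,g)$. The form $P(f,g):=(Af,(1-A)g)$ satisfies $0\le P\le Q$, so it extends to a continuous nonnegative form on $\mathcal Q$.

Choose $0\le f_n\in C_0^\infty$ with $f_n\to w$ in $\mathcal Q$. Since $(1-A)^2\le1-A$, the sequence $(1-A)f_n$ converges in $H^1$. Since $Wf_n\to Ww$ in $L^1$, its limit is $g:=w-G^\lambda(Ww)\le b$. Therefore
$$
\int Wf_nb\ \ge\ \int Wf_ng=\lim_{m\to\infty}P(f_n,f_m)=P(f_n,w).
$$
Letting $n\to\infty$ gives $\int Wwb\ge P(w,w)\ge0$.
\end{proof}

\subsection{Proof of Theorem \ref{qthm}}
We use an inequality of Beliy and Sem\"enov, stated and proved in \cite[Proposition 2]{GK}: for $W\ge0$ and $1<q<\infty$, the operator $W^{1/q}GW^{1/q'}$ has norm at most $\frac{qq'}4\tau_1(W)$ on $L^q$. Equivalently, $f\mapsto G(Wf)$ has norm at most $\tau_1(W)/\beta(q)$ on $L^q(W\,dx)$.

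\begin{proof}[Proof of Theorem \ref{qthm}]
Let $u\in Y^q_V$ be a solution. Around a given point take balls $B\Subset B'\Subset\Omega$ with $\beta':=\tau_1(\one_{B'}V)<\beta(q)\le1$. Put $W:=\one_B|V|$ and $Tf:=G(Wf)$. The function $u-G(-\one_{B'}\Delta u)$ is harmonic in $B'$, hence bounded in $B$. Thus
$$
|u|\le T|u|+h\quad\text{in }B,\qquad h:=G(\one_{B'\setminus B}|Vu|)+C.
$$
Here $h\in L^q(W\,dx)$ is positive, and harmonic in $B$. The norm of $T$ on $L^q(W\,dx)$ is less than $1$. By iteration, $|u|\le w:=\sum_{k\ge0}T^kh$ a.e. on $\{W>0\}$, and $w\in L^q(W\,dx)$. In particular, $w=h+G(Ww)\in L^1(B)$.

Define $w_n$ by the same series with $W_n:=\min(W,n)$ in place of $W$. Then $w_n\uparrow w$ and $-\Delta w_n=W_nw_n$ in $B$. By elliptic regularity $w_n\in H^2_{\loc}(B)$. Let $0\le\chi\in C_0^\infty(B)$, $m:=(d+2)/2$ and $2^*:=2d/(d-2)$. Test the equation with $\chi^{2m}w_n$ and apply H\"older's inequality:
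$$
(1-\beta')^{1/2}\|\nabla(\chi^mw_n)\|_2\le\|w_n\nabla\chi^m\|_2
\le C\|\chi^mw_n\|_{2^*}^{1-1/m}\|w\|_{L^1(B)}^{1/m}.
$$
By Sobolev's inequality, $\|\nabla(\chi^mw_n)\|_2$ is bounded uniformly in $n$. Hence
$$
\int W\chi^{2m}|u|^2\le\sup_n\int W\chi^{2m}w_n^2<\infty.
$$
So $u\in Y_V^2$, and therefore $u\in H^1_{\loc}$, as explained in the Introduction. Now SUC follows from Theorem \ref{main} if $d=3$, and from \cite[Theorem 2]{KS} if $d\ge4$.
\end{proof}

\section{Proof of Theorem \ref{exthm}}
\label{examples}

Let $E(x):=|x|^{2-d}$, and put
$$
r_k:=1-2^{-k},\qquad m_k:=2^{-k^2},\qquad \ell_k:=2^{-(d+5)k}.
$$
The index $k$ starts from a large $k_0$, and the constants below do not depend on $k$ or $k_0$. We first construct a sum of poles that vanishes outside $B(1)$.

\begin{lemma}
\label{poles}
There are finite sets $Z_k$, $k\ge k_0$, and real numbers $c_z$, $z\in Z_k$, with the following properties.

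(i) $Z_{k_0}=\{0\}$. For $k>k_0$, the set $Z_k$ lies in the lattice $\ell_k\mathbb Z^d$ and in the shell $r_k+2^{-k-4}\le|x|\le r_{k+1}-2^{-k-4}$.

(ii) $|c_z|\ge m_k\ell_k^{d+1}$ for $z\in Z_k$, and $\sum_{z\in Z_k}|c_z|\le C4^km_k$.

(iii) The function $h_k:=\sum_{j<k}\sum_{z\in Z_j}c_zE(\cdot-z)$ satisfies $|h_k(x)|\le m_k$ for $|x|\ge r_k$.
\end{lemma}

\begin{proof}
Take $c_0:=2^{2-d}m_{k_0+1}$. Then (ii) holds for $k=k_0$, and (iii) for $k\le k_0+1$. Suppose that $h_k$ has been constructed for some $k>k_0$. Choose a smooth $\chi$ that equals $0$ for $|x|\le r_k+2^{-k-3}$ and $1$ for $|x|\ge r_{k+1}-2^{-k-3}$, with $|\nabla^j\chi|\le C2^{jk}$ for $j\le2$.

The function $\chi h_k$ is smooth and tends to $0$ at infinity. So $\chi h_k=-E*f$, where $f$ is a constant multiple of $\Delta(\chi h_k)$. By the gradient estimate for harmonic functions, $|f|\le C4^km_k$.

Let $I_z$, $z\in\ell_k\mathbb Z^d$, be the cube of side $\ell_k$ centred at $z$, and let $Z_k$ consist of those $z$ for which $I_z$ meets $\supp f$. Put $c_z:=\int_{I_z}f$ if this number has modulus at least $m_k\ell_k^{d+1}$, and $c_z:=m_k\ell_k^{d+1}$ otherwise. Then (i) and (ii) hold, since $\#Z_k\le C\ell_k^{-d}$. For $|x|\ge r_{k+1}$,
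\begin{align*}
|h_{k+1}(x)|&=\Bigl|\sum_{z\in Z_k}c_zE(x-z)-E*f(x)\Bigr|\\
&\le C4^km_k\ell_k2^{(d-1)k}+Cm_k\ell_k2^{(d-2)k}\le C2^{-4k}m_k\le m_{k+1}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{exthm}]
We replace each pole by a rescaled copy of a profile $\Phi\in L^1_{\loc}$ such that
\begin{equation}
\label{profile}
\begin{gathered}
\Phi=E\ \text{ outside }B(1),\qquad \Phi\ge1\ \text{ in }B(1),\\
-\Delta\Phi=W\Phi\in L^1,\qquad 0\le W\le C|x|^{-2}\one_{B(1)}.
\end{gathered}
\end{equation}
The profile and the radii $0<\varepsilon_k\le2^{-k^{3/2}}$ will be specified in each case. For $z\in Z_k$ put
$$
B_z:=B(z,\varepsilon_k),\qquad
\Phi_z(x):=\varepsilon_k^{2-d}\Phi\Bigl(\frac{x-z}{\varepsilon_k}\Bigr),\qquad
W_z(x):=\varepsilon_k^{-2}W\Bigl(\frac{x-z}{\varepsilon_k}\Bigr).
$$
The ball $B_z$ is at distance at least $\ell_k/2$ from all the other balls. Define
$$
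u:=\sum_k\sum_{z\in Z_k}c_z\Phi_z.
$$
The series converges in $L^1_{\loc}$, and the series of Laplacians converges in $L^1$. By Lemma \ref{poles}(iii), $u=\lim h_k=0$ outside $B(1)$.

On $B_z$, $z\in Z_k$, the terms with index $j<k$ add up to $h_k$. Hence
$$
|u-c_z\Phi_z|\le m_k+C\ell_k^{2-d}\sum_{j\ge k}4^jm_j\quad\text{on }B_z.
$$
In view of the lower bound for $|c_z|$, there is $A=A(d)$ such that
\begin{equation}
\label{core}
|u/c_z-\Phi_z|\le2^{Ak}\le\delta_k\Phi_z\quad\text{on }B_z,\qquad \delta_k:=2^{Ak}\varepsilon_k^{d-2}.
\end{equation}
For large $k_0$ all $\delta_k$ are less than $1/2$. In particular, $u\not\equiv0$. Set $V:=c_zW_z\Phi_z/u$ on each $B_z$, and $V:=0$ elsewhere. Then $-\Delta u=Vu$, $V\ge0$, and
\begin{equation}
\label{VW}
|V-W_z|\le2\delta_kW_z\quad\text{on }B_z.
\end{equation}
For $1\le p<d/2$ this gives $\int V^p\le C_p\sum_k\ell_k^{-d}\varepsilon_k^{d-2p}<\infty$.

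Let $s=1$ or $s=(d-1)/2$. Write $V^{s/2}(-\Delta)^{-s}V^{s/2}=D+R$, where $D$ is the direct sum of the diagonal blocks acting on the spaces $L^2(B_z)$. By (\ref{VW}) and scaling, the block corresponding to $z\in Z_k$ has norm at most $(1+2\delta_k)^s\tau_s(W)$. Further, $\int_{B_z}V^s\le C\varepsilon_k^{d-2s}$, and distinct balls with indices $k,j$ are at distance at least $\frac12(\ell_k\ell_j)^{1/2}$. So the Hilbert--Schmidt norm of $R$ satisfies
\begin{equation}
\label{HS}
\|R\|_{\rm HS}\le C\sum_{k\ge k_0}\ell_k^{-d}(\varepsilon_k/\ell_k)^{d-2s}<\infty.
\end{equation}
It follows that
\begin{equation}
\label{tau}
\tau_s(V)\le\tau_s(W)+o(1)\qquad(k_0\to\infty).
\end{equation}

\emph{Proof of} (a). Take $\varepsilon_k:=2^{-k^{3/2}}$ and $\Phi:=E*\omega$, where $0\le\omega\in C_0^\infty(B(1))$ is radial with $\int\omega=1$. Then (\ref{profile}) holds with $W:=-\Delta\Phi/\Phi\in C_0^\infty$. All derivatives of $\Phi$ are bounded, and $\sum4^km_k\varepsilon_k^{-M}<\infty$ for every $M$. Hence $u\in C_0^\infty$. By (\ref{tau}), $V\in\mathcal F^d_{C_d,\loc}$.

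Since $\Phi=G(W\Phi)$, Schur's test gives $\tau_1(W)\le1$. Now take $s=1$ and restrict $D+R$ to a ball of radius $\rho\to0$. The norm of the restriction of $R$ tends to $0$, uniformly in the centre, by (\ref{HS}). For fixed $k_1$ the same is true of the finitely many blocks with $k\le k_1$, because $V$ is bounded on them. The other blocks have norm at most $1+2\sup_{k>k_1}\delta_k$. Letting $k_1\to\infty$ gives $V\in F_{1,\loc}$.

\emph{Proof of} (b). Keep the same profile. Take $\varepsilon_k:=2^{-k^{3/2}}$ if $d\ge5$, and $\varepsilon_k:=\exp(-2^{k^{3/2}})$ if $d=4$. In both cases the operator $G^1=(1-\Delta)^{-1}$ satisfies
$$
G^1\Phi_z\ge c\int_{\varepsilon_k<|y|<1}|y|^{4-2d}\,dy\ge c'2^{k^{3/2}}\quad\text{on }B_z,\ z\in Z_k.
$$
This is the step that fails for $d=3$. Put $a_z:=2^{-k}\ell_k^d$ for $z\in Z_k$, so that $\sum_z a_z\le C$, and define
$$
F:=\sum_za_zW_z\Phi_z,\qquad \Psi:=G^1F=\sum_za_z(\Phi_z-G^1\Phi_z)>0.
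$$
For large $k_0$, (\ref{core}) gives
$$
\Psi/a_z\le\Phi_z-c'2^{k^{3/2}}+C\ell_k^{2-d}/a_z\le\Phi_z-2^{Ak}\le u/c_z\quad\text{on }B_z.
$$
Therefore $V\Psi\le F$, and so $G^1(V\Psi)\le\Psi$. By Schur's test $\|V^{1/2}G^1V^{1/2}\|_{2\to2}\le1$. This means that $\int V|f|^2\le\|\nabla f\|_2^2+\|f\|_2^2$, so $V\in\mathcal S_{\loc}$.

If $d\ge5$, then $u\in C_0^\infty\subset Y_V$ as in (a). Let $d=4$, $K=\bar B(1)$ and $\lambda=2$. Take a real $\chi\in C_0^\infty$ equal to $1$ on $B(2)$. Integration by parts and (\ref{VW}) give
$$
Q_K(\chi\Phi_z)\le\int_{B_z}(W_z-V)\Phi_z^2+\|\Phi_z\nabla\chi\|_2^2+2\|\chi\Phi_z\|_2^2
\le C\Bigl(2^{Ak}+\log\frac1{\varepsilon_k}\Bigr)\le C2^{k^{3/2}}.
$$
By Lemma \ref{poles}(ii), the series $u=\sum c_z\chi\Phi_z$ converges absolutely in $\mathcal Q_K$. Thus $u\in Y_V$ by (\ref{global}).

\emph{Proof of} (c). Take $\varepsilon_k:=2^{-k^{3/2}}$, choose $\beta'\in(\beta(q),\beta)$, and put
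$$
W:=\beta'\frac{(d-2)^2}{4|x|^2}\one_{B(1)},\qquad \sigma_\pm:=\frac{d-2}2\bigl(1\pm\sqrt{1-\beta'}\bigr),
$$
$$
\Phi(x):=\frac{\sigma_+|x|^{-\sigma_+}-\sigma_-|x|^{-\sigma_-}}{\sigma_+-\sigma_-}\quad\text{for }|x|<1.
$$
On the unit sphere $\Phi$ matches $E$ together with its first derivatives. Also $\Phi\ge|x|^{-\sigma_+}$ in $B(1)$, and $\sigma_+<d-2$. So (\ref{profile}) holds. The inequality $\beta'>\beta(q)$ is equivalent to $q\sigma_+<d-2$, that is, to $\int W\Phi^q<\infty$. By (\ref{core}) and (\ref{VW}),
$$
\int V|u|^q\le C\sum_k\varepsilon_k^{(d-2)(1-q)}\sum_{z\in Z_k}|c_z|^q<\infty,
$$
so $u\in Y^q_V$. Hardy's inequality gives $\tau_1(W)\le\beta'$, and its fractional version \cite{SW} gives $\tau_{(d-1)/2}(W)\le C(d)\beta^{(d-1)/2}$. It remains to apply (\ref{tau}) with $k_0$ large.
\end{proof}

\end{document}
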